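\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,chngcntr}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\renewcommand{\thesection}{\Alph{section}}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}

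\begin{document}

\title{The distribution of individual Hodge loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how a single irreducible component of the locus of Hodge classes is distributed in a family of surfaces of arbitrary geometric genus $p$, with large monodromy and more than $p$ moduli. We prove an analogue of Ratner's theorem for the foliation by Hodge loci of real classes, and deduce that almost every component is, by itself, equidistributed with respect to the top Chern form of the Hodge bundle. If the local monodromy is finite in codimension $p+1$, the same holds for every generic sequence of components. This applies to the Noether--Lefschetz locus of quintic surfaces.
\end{abstract}

\maketitle

\section{Overview}

\subsection{Hodge loci of quintic surfaces}

This paper is about the position of a \emph{single} irreducible component of the locus of Hodge classes in the base of a family. We begin with a classical example.

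A smooth quintic surface in $\PP^3$ has $h^{2,0}=4$, and so a primitive integral class stays of type $(1,1)$ on a locus of codimension at most four in the space $\PP^{55}$ of all quintics. By an argument of Green \cite{CHM}, the union of these loci is dense. Tayou and Tholozan \cite{TT} proved that the \emph{sum} of the components of codimension four and discriminant at most $K$ becomes equidistributed as $K\to\infty$. There are two obstacles to saying anything about one component.
\begin{itemize}
\item The known arguments are local. They produce a small sheet of the Noether--Lefschetz locus for every lattice vector in an open cone, but cannot tell which sheets belong to the same component.
\item For quartics, the components are Shimura varieties, and one can use Ratner's theorems \cite{Ratner,CU}. For quintics, the image of the period mapping has dimension $40$ in a domain of dimension $182$, and is not homogeneous.
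\end{itemize}

Call a sequence of subvarieties \emph{generic} if every proper Zariski-closed subset contains only finitely many of its terms.

\begin{theorem}\label{thm:quintic}
Let $Z_i\subseteq\PP^{55}$ be a generic sequence of irreducible components of the Noether--Lefschetz locus of quintic surfaces. Then the currents $[Z_i]/\deg Z_i$ converge to a positive multiple of the fourth Chern form of the Hodge bundle. In particular, the components that miss a given nonempty open set, in the classical topology, are not Zariski dense.
\end{theorem}

\subsection{Statement of the results}

Let $X$ be a smooth connected projective variety of dimension $n$, with K\"ahler form $\kappa$. Let $\shH$ be a polarized variation of $\ZZ$-Hodge structure of weight zero on a Zariski-open subset $X_0$, whose only nonzero Hodge numbers are
\[
h^{1,-1}=h^{-1,1}=p\qquad\text{and}\qquad h^{0,0}=q.
\]
We write $H$ for a fiber of the local system, and take the polarization $Q$ to be positive on real classes of type $(0,0)$. We assume throughout that
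\begin{itemize}
\item $2p+q\geq5$, and the Zariski closure of the monodromy group contains $G=\SO(H,Q)$;
\item the differential of the period mapping has rank at least $p+1$ somewhere.
\end{itemize}
A \emph{Hodge locus} is the closure in $X$ of the image of an irreducible component of the locus of nonzero integral Hodge classes. It is algebraic by the theorem of Cattani, Deligne, and Kaplan \cite{CDK}, and its expected dimension is $d=n-p\geq1$. Put $\deg Z=\int_Z\kappa^d$, and let $c_k$ be the Chern forms of $F^1\shH$ for the Hodge metric.

\begin{theorem}\label{thm:main}
Suppose that the local monodromy of $\shH$ is finite at every point outside a Zariski-closed subset of $X$ of codimension at least $p+2$. If $Z_i$ is a generic sequence of Hodge loci, then $\dim Z_i=d$ for large $i$, and as currents on $X$,
\[
\lim_{i\to\infty}\frac{[Z_i]}{\deg Z_i}=\frac{c_p}{\int_{X_0}c_p\wedge\kappa^d}.
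\]
\end{theorem}

With no condition on the degenerations, we have the following result. It applies to surfaces of every degree $\geq4$ in $\PP^3$.

\begin{theorem}\label{thm:general}
Suppose that the period mapping is an immersion at some point. There is a hypersurface $Y\supseteq X\setminus X_0$ such that every Hodge locus $Z\not\subseteq Y$ has dimension $d$, and such that the following holds.
\begin{enumerate}
\item If $Z_i\not\subseteq Y$ are distinct Hodge loci, then every limit of $[Z_i]/\deg Z_i$ is a constant multiple of $c_p$ on $X\setminus Y$.
\item Fix a nonzero continuous function $\psi\geq0$ with compact support in $X_0$, and put $w(Z)=\int_Z\psi\kappa^d$. Among the Hodge loci $Z\not\subseteq Y$ of classes with $Q(h,h)\leq K$, choose one with probability proportional to $w(Z)$. As $K\to\infty$, the current $[Z]/w(Z)$ on $X_0$ converges in probability to $c_p/\int\psi\,c_p\wedge\kappa^d$.
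\end{enumerate}
\end{theorem}

In (a), we do not exclude that some or all of the mass escapes to $Y$. I expect that this never happens for generic sequences, but I can prove it only under the hypothesis of Theorem~\ref{thm:main}.

\subsection{Hodge loci of real classes}

Schnell \cite{Schnell} describes the limits of integral classes of bounded self-intersection. Here the self-intersection is unbounded, and the limits of $h/\sqrt{Q(h,h)}$ are \emph{real} classes. Define
\[
M=\{v\in H_\RR\mid Q(v,v)=1\},\qquad S=\{(x,v)\mid x\in X_0,\ v\in\shH^{0,0}_{\RR,x},\ Q(v,v)=1\}.
\]
The quadric $M$ has dimension $b=2p+q-1$ and an invariant volume density $dv$. Parallel transport gives local mappings $S\to M$, whose fibers are the complex-analytic sets $L_v$ where $v$ has type $(0,0)$.

Let $S^*\subseteq S$ be the set of points over $X\setminus Y$ at which these mappings are submersions. It is foliated by complex manifolds of dimension $d$. An \emph{invariant measure} $\mu$ is a compatible collection of Radon measures on the local leaf spaces, which are open subsets of $M$. Its \emph{volume} is $\int_{S^*}\kappa^d\,d\mu$. Both $dv$ and the leaves that come from Hodge loci are examples.

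\begin{theorem}\label{thm:measures}
In the situation of Theorem~\ref{thm:general}, every invariant measure of finite volume on $S^*$ is the sum of a constant multiple of $dv$ and a countable combination of leaves that come from Hodge loci.
\end{theorem}

The proof has two parts. In Chapter~\ref{ch:local}, we attach to any singular measure without atoms a convex function on the space of inner products. The Hodge metric is harmonic along the leaves, and this forces the variation to split along them; the Ax--Schanuel theorem confines such leaves to $Y$. In \S\ref{par:ergodic}, we prove that $dv$ is ergodic. Theorem~\ref{thm:main} needs one more ingredient, an isoperimetric inequality on covering spaces of $X$ (\S\S\ref{par:sections}--\ref{par:escape}).

\subsection{Earlier work}

The closest results are the averaged equidistribution theorems of Tayou \cite{Tayou} and Tayou--Tholozan \cite{TT}, and the theorem of Clozel and Ullmo \cite{CU} about individual special subvarieties of Shimura varieties. Baldi, Klingler, and Ullmo \cite{BKU} showed that, for simple monodromy, Hodge loci of positive period dimension are not Zariski dense in level at least three. This explains our restriction on the Hodge numbers. The use of the Ax--Schanuel theorem in \S\ref{par:degenerate} follows their method.

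Theorem~\ref{thm:measures} is a relative of the measure rigidity theorems of Benoist--Quint \cite{BQ}, Eskin--Mirzakhani \cite{EM}, Brown--Eskin--Filip--Rodriguez Hertz \cite{BEFR}, and B\'enard--Zhang \cite{BZ}, although the proof uses none of them. Several ideas are borrowed. Averaging entropy over scales is a technique of Hochman and Shmerkin \cite{HS}. The derivatives of entropy under Gaussian smoothing are familiar in information theory \cite{PP}. Subharmonicity of the Hodge norm along leaves is used by Forni and by Filip \cite{Filip}, and Corollary~\ref{cor:noflat} is a version of Furstenberg's lemma. The strategy of proving ergodicity through errors of size $o(\eps)$ goes back to Sinai and Chernov \cite{SC}.

\section{Local analysis of singular measures}\label{ch:local}

\subsection{Main result}

In this chapter, $M$ is any manifold of dimension $b\geq2$ with a smooth volume density. Let $\cP_v$ be the symmetric space of inner products on $T_vM$ that induce this density. A subset of $\cP_v$ is \emph{split} if some decomposition of $T_vM$ into two nonzero subspaces is orthogonal for all of its elements.

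\begin{theorem}\label{thm:local}
Let $\mu$ be a singular Radon measure on $M$ without atoms. To $\mu$-almost every $v$, one can attach, measurably, a convex function $\Psi_v$ on $\cP_v$, uniformly Lipschitz and defined up to an additive constant, and a continuous mapping $\Pi_v$ from $\cP_v$ to the probability measures on $\PP(T_vM)$, such that:
\begin{enumerate}
\item The construction is local and commutes with volume-preserving diffeomorphisms.
\item If the set $K_v$ of minima of $\Psi_v$ is not split, then $\Pi_v$ is constant on $K_v$.
\end{enumerate}
\end{theorem}

Roughly speaking, $d\Psi_v$ is the Fisher information of a Gaussian smoothing of $\mu$, averaged over scales. If $K_v$ is not split, then $\mu$ consists of isolated clusters at the relevant scales, and $\Pi_v$ records the direction between two points of one cluster.

\subsection{Smoothing}

We work in a chart where the density is Lebesgue measure, and assume that $\mu$ is finite. An inner product is recorded by its inverse matrix $\Sigma$, and is used to raise and lower indices; pointwise formulas can thus be checked for $\Sigma=1$. For $s\leq-1$, put $\eps=e^{s/2}$ and $D=\eps\,\partial/\partial v$, and let $\gamma$ be the centered Gaussian density with covariance $\eps^2\Sigma$. For a symmetric matrix $A$, define
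\[
f=\gamma*(\mu+dv)\geq1,\quad \xi=D\log f,\quad P=-D^2\log f,\quad g_A=A(\xi,\xi),\quad g=|\xi|^2.
\]
Let $P^0$ be the traceless part of $P$. Under the probability measure
\[
\pi(dv')=f(v)^{-1}\gamma(v-v')\,(\mu+dv)(dv'),
\]
the vector $z=(v'-v)/\eps$ has mean $\xi$ and covariance $1-P$, and $D\pi=(z-\xi)\pi$. Hence $P\leq1$ and $r=\tr(1-P)\geq0$. Given a smooth function $\psi$ on projective space, put
\[
N=\iint\psi([v'-v''])\,\pi(dv')\,\pi(dv'').
\]
This makes sense because $\mu$ has no atoms. Finally, for $0<\delta<1/2$, put
\[
W=f^{1-\delta}\qquad\text{and}\qquad\Lambda=g+g^2+|P|^2.
\]
Note that $gr\leq C\Lambda$.

Let $\partial_A$ be the derivative with respect to $\Sigma$ in the direction $A$, and put $L_A=\frac12\tr(AD^2)$. The heat equation says that $\partial_A\gamma=L_A\gamma$. The operator $\cL_AU=f^{-1}(\partial_A-L_A)(fU)$ therefore kills $\xi$ and $\pi$, and it satisfies
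\[
\cL_A(U_1U_2)=U_1\cL_AU_2+U_2\cL_AU_1-A(DU_1,DU_2).
\]
It follows that
\begin{gather}
\cL_Ag_B=-\tr(APBP),\qquad |DN|\leq C\sqrt r,\qquad |\cL_AN|\leq C|A|r,\label{eq:L}\\
(\partial_A-L_A)(WU)=W\bigl(\cL_AU+\delta A(\xi,DU)+\tfrac12\delta(1-\delta)g_AU\bigr).\label{eq:W}
\end{gather}

Since $f\geq1$, the region $|z|\geq|s|$ contributes $O(\eps^k)$, for every $k$, to each moment of $\pi$. Consequently $\xi$, $P$, $N$, and their derivatives by $D$ and $\partial_A$, are all $O(|s|^C)$. We allow $\Sigma$, $A$, $B$, $\psi$ to depend smoothly on $v$, with the understanding that they are substituted \emph{after} $D$ has been applied. For a test function $\phi$ and a polynomial $U$ in the quantities above, integration by parts then gives
\begin{equation}\label{eq:parts}
\int\phi\,D_i(WU)\,dv=O(\eps|s|^C),
\end{equation}
uniformly in $\delta$. We write
\[
\br U=\frac\delta2\int_{-\infty}^{-1}\int\phi\,WU\,dv\,ds,
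\]
and use $o(1)$ for terms that go to zero with $\delta$. By \eqref{eq:parts}, divergences contribute $o(1)$.

\begin{lemma}\label{lem:averages}
For $\phi\geq0$, the following holds up to $o(1)$.
\begin{enumerate}
\item $\br g=\mu(\phi)$.
\item $\br\Lambda\leq C\mu(\phi)$, with $C$ depending only on $b$.
\item $\br{g_B}=\br{\tr(BP^2)}$.
\item $\frac{b-1}{b}\br{gr}=\br{b|P^0|^2-P^0(\xi,\xi)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:W}, we have $\partial_sW=L_\Sigma W+\frac12\delta(1-\delta)Wg$. Integrate this against $\phi$ over $s\leq s_0$. As $s\to-\infty$, the function $f$ is locally bounded in $L^1$, and tends to $1$ almost everywhere because $\mu$ is singular; thus $W\to1$ in $L^1_{\mathrm{loc}}$. At $s=s_0$, we have $W\to f$ as $\delta\to0$. For very negative $s_0$, the integral $\int\phi(f-1)\,dv$ is close to $\mu(\phi)$, and the contribution of $L_\Sigma W$ is small by \eqref{eq:parts}. The range $s\geq s_0$ contributes $O(\delta)$ to $\br g$. This proves (a).

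The identity
\[
D\cdot(Wg\xi)=W\bigl((1-\delta)g^2-2P(\xi,\xi)-g\tr P\bigr)
\]
and the inequality $P\leq1$ give $(1-\delta)\br{g^2}\leq(b+2)\br g+o(1)$. Since $D$ contains the factor $\eps$, formula \eqref{eq:W} also gives
\[
\partial_s(Wg_B)=L_\Sigma(Wg_B)+W\bigl(g_B-\tr(BP^2)+O(\delta|P|g+\delta g^2)\bigr).
\]
Integrate over $s_1\leq s\leq-1$. By (a), the boundary term at $s_1$ goes to zero along some sequence $s_1\to-\infty$. For $B=\Sigma$, we can absorb the term $\delta|P|g$ and get (b). Then (c) follows.

Third derivatives cancel in
\[
D\cdot\bigl(W((\tr P)\xi-P\xi)\bigr)=W\bigl((1-\delta)(g\tr P-P(\xi,\xi))-(\tr P)^2+|P|^2\bigr).
\]
With $P=\lambda+P^0$, this says that
\[
\br{(b-1)\lambda g-P^0(\xi,\xi)}=\br{b(b-1)\lambda^2-|P^0|^2}+o(1).
\]
By (c), $\br g=\br{b\lambda^2+|P^0|^2}+o(1)$. Eliminating $\lambda^2$ and using $r=b(1-\lambda)$ gives (d).
\end{proof}

\subsection{Construction of the convex function}

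Let $\Sigma_t$ be a path of unimodular inner products, which may depend on $v$, and put $A=\dot\Sigma_t$; then $\tr A=0$. The formulas below are to be read after integration in $t$. From \eqref{eq:L}, \eqref{eq:W}, and Lemma~\ref{lem:averages}(b), we get
\begin{equation}\label{eq:dJ}
\tfrac{d}{dt}\br{g_B}=\br{g_{\dot B}-\tr(APBP)}+o(1).
\end{equation}

\begin{lemma}\label{lem:dPi}
Put $e=\sqrt{\Lambda(|P^0|^2+gr)}\leq C\Lambda$. Then $\bigl|\frac d{dt}\br{gN}\bigr|\leq C\br{|A|e}+o(1)$.
\end{lemma}

\begin{proof}
Up to $O(\delta\Lambda)$, the function $W^{-1}(\partial_A-L_A)(WgN)$ equals
\[
g_AN-\tr(AP^2)N+g\cL_AN+2A(P\xi,DN).
\]
Since $\tr A=0$, the last three terms are $O(|A|e)$. For the first, write $bg_A=g_Ar+g_A\tr P$, and use
\[
D\cdot\bigl(WN(gA\xi-g_A\xi)\bigr)=W\bigl(Ng_A\tr P-Ng\tr(AP^0)+O(|A|g^{3/2}\sqrt r)\bigr).\qedhere
\]
\end{proof}

Fix an ultrafilter along which $\delta\to0$. By Lemma~\ref{lem:averages}(a), there are bounded densities with
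\[
\lim\br{g_A}=\int\phi\,J_v(\Sigma)(A)\,d\mu,\qquad\lim\br{gN}=\int\phi\,\Pi_v(\Sigma)(\psi)\,d\mu,
\]
and $\Pi_v(\Sigma)$ is a probability measure. Join two fields $\Sigma_0,\Sigma_1$ by geodesics. By \eqref{eq:dJ} and Lemma~\ref{lem:dPi}, the densities for $\Sigma_0$ and $\Sigma_1$ differ almost everywhere by at most a constant times the distance from $\Sigma_0(v)$ to $\Sigma_1(v)$. Using a countable dense set of constant fields, we thus obtain, for almost every $v$, a bounded continuous one-form $J_v$ and a continuous mapping $\Pi_v$ on $\cP_v$. The densities for an arbitrary smooth field are their values at $\Sigma(v)$.

The form $J_v$ is exact. Indeed, integrate $\partial_AW=L_AW+\frac12\delta(1-\delta)Wg_A$ around a loop, and discard $L_AW$ as in the proof of Lemma~\ref{lem:averages}(a). Define $\Psi_v$ by $d\Psi_v=J_v$.

The covariant acceleration of $\Sigma_t$ is $A'=\dot A-A^2$. Combining \eqref{eq:dJ} for $B=A$ with Lemma~\ref{lem:averages}(c) for $B=A^2$, we arrive at the main identity
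\begin{equation}\label{eq:convex}
\tfrac d{dt}\br{g_A}=\br{g_{A'}}+\tfrac12\br{|[A,P]|^2}+o(1).
\end{equation}
On a geodesic, $A'=0$, and so $\Psi_v$ is convex.

To prove Theorem~\ref{thm:local}(a), recall that only the region $|z|\leq|s|$ matters. There, a volume-preserving diffeomorphism changes $z$ by its derivative at $v$, up to $O(\eps s^2)$. It changes $[v'-v'']$ by the same linear mapping, up to $O(\eps|s|)$. If we transport $\Sigma$, $A$, and $\psi$ by this derivative, then $\log f$, $g_A$, and $N$ change by $O(\eps|s|^C)$, which does not affect the limits.

\subsection{The set of minima}

It remains to prove Theorem~\ref{thm:local}(b). Consider a smooth family $\Sigma(t)$ of unimodular inner products, $t\in[0,1]^k$, independent of $v$. Suppose that, for each $t$, the only symmetric matrices that commute with all $A_i=\partial\Sigma/\partial t_i$ are the scalars. Then $|P^0|^2\leq C\sum|[A_i,P]|^2$. Put $\eta(v)=\max_t|d\Psi_v(\Sigma(t))|$. Integrating \eqref{eq:convex} over the cube gives
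\[
\lim\int\br{|P^0|^2}\,dt\leq C\mu(\phi\eta).
\]
For $0<\tau<1$, we have
\[
\sqrt\Lambda\,|P^0|\leq\tau^2\Lambda+\tau^{-2}|P^0|^2,\qquad e\leq\tau\Lambda+\tau^{-1}(|P^0|^2+gr).
\]
By Lemma~\ref{lem:averages}(b) and (d), it follows that $\lim\int\br e\,dt\leq C\mu\bigl(\phi(\tau+\tau^{-3}\eta)\bigr)$. Since $\phi\geq0$ is arbitrary, Lemma~\ref{lem:dPi} shows that, for every test function $\beta$ on the open cube,
\[
\Bigl|\int\frac{\partial\beta}{\partial t_i}\,\Pi_v(\Sigma(t))(\psi)\,dt\Bigr|\leq C\bigl(\tau+\tau^{-3}\eta(v)\bigr)
\]
for almost every $v$. The condition on the family is open, and $C$ is locally bounded, in the $C^2$-topology. By separability and continuity, one null set therefore serves for all $\Sigma$, $\beta$, $\psi$, $\tau$. Outside this null set, $\Pi_v$ is constant on every such family that is contained in $K_v$.

Being closed and convex, $K_v$ is the closure of a connected totally geodesic submanifold \cite[Theorem~1.6]{CG}. If a symmetric matrix commutes with a tangent space of this submanifold, its eigenspaces are orthogonal for every element of $K_v$. So if $K_v$ is not split, the submanifold is covered by families of the above kind, and $\Pi_v$ is constant on $K_v$. \qed

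\section{The foliation by Hodge loci}

\subsection{Setup and basic properties}

In this chapter, the period mapping is an immersion at some point. Then $p<n\leq pq$, and so $q\geq2$. Write $\nabla=\nabla^h+\theta+\bar\theta$, where $\nabla^h$ is the metric connection and $\theta$ the Higgs field, and put $E=\shH/F^0\shH$. The derivative of $S\to M$ is $\nabla^hv+\theta v+\bar\theta v$. It is surjective exactly when $\theta v\colon T_xX\to E_x$ is surjective, that is, when
\[
\sigma=\wedge^p(\theta v)\in\Omega^p_X\otimes\det E
\]
is nonzero. Along a leaf, $\nabla^hv=0$, the section $\sigma$ is holomorphic, and $T_vM=v^\perp$ is a real variation of Hodge structure. Its Hodge metric is a pluriharmonic mapping to $\cP_v$, hence harmonic for every K\"ahler metric.

An invariant measure defines a current on $X\setminus Y$ by integration over the leaves. For $dv$, this current is the average of $i^{p^2}\sigma\wedge\bar\sigma$ over the fibers of $S$, up to a constant, and is a positive multiple of $c_p$ \cite{TT}. (In Wick's formula, the terms that pair $\theta$ with $\theta$ vanish because $\theta\wedge\theta=0$; the others give the determinant of the curvature.)

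We shall use two standard facts repeatedly. In a family of subanalytic sets with compact total space, the number of connected components and the volume are uniformly bounded \cite{DM}. By Lelong's inequality, a $d$-dimensional analytic subset of a ball has volume bounded from below as soon as it meets a smaller ball.

\subsection{Degenerate leaves}\label{par:degenerate}

In this section, we may pass to a double covering and assume that the monodromy lies in $G$. Let $\Fr\to X_0$ be the algebraic principal $G_\CC$-bundle of oriented isometries $H_\CC\to\shH_x$, with its flat connection. We use the Ax--Schanuel theorem in the following form \cite[Theorem~A]{BCFN}; see also \cite{BT}. \emph{If an irreducible analytic germ $L\subseteq X_0$ has a horizontal lift into an algebraic subset of $\Fr$ of codimension greater than $n-\dim L$, then $L$ lies in a subvariety whose monodromy is not Zariski dense in $G$.}

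\begin{lemma}\label{lem:AS}
Let $k\geq1$, and let $V_\tau$ be an algebraic family of closed subsets of $\Fr$ of codimension greater than $n-k$. Then the germs of dimension at least $k$ that lift horizontally into some $V_\tau$ all lie in one proper Zariski-closed subset of $X$.
\end{lemma}

\begin{proof}
We may assume that the period mapping is an immersion. A subvariety of positive dimension then has infinite monodromy. Its connected algebraic monodromy group is normal in its generic Mumford--Tate group. Since $G$ is almost simple, the second group is a proper subgroup of $G$ whenever the first one is. By \cite{CDK}, our germs therefore lie in a countable union of proper subvarieties.

On the other hand, horizontal sections are definable in $\RR_{\mathrm{an},\exp}$ on the sets of a finite definable covering of $X_0$, because the connection is regular with quasi-unipotent local monodromy; compare \cite{BKT}. The set of base points of our germs is thus definable, and so it is a finite union of connected real-analytic manifolds \cite{DM}. By Baire's theorem, each of them lies in one subvariety.
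\end{proof}

Fix $v_0\in M$. The frames that take $v_0$ into $F^0$ form an irreducible subvariety $\Fr_0\subseteq\Fr$ of codimension $p$, and every $L_v$ locally lifts horizontally into it.

\begin{proposition}\label{prop:Y}
There is a hypersurface $Y\supseteq X\setminus X_0$ such that, on $X\setminus Y$:
\begin{enumerate}
\item The section $\sigma$ does not vanish identically on any component of any $L_v$. In particular, these components have dimension $d$.
\item On a connected open piece of a leaf, every flat endomorphism of $v^\perp$ that is self-adjoint for the Hodge metric is a scalar. In other words, the Hodge metrics along the piece do not form a split set.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\sigma$ vanished on all of $\Fr_0$, the local mappings $F^0\shH\to H_\CC$ would nowhere be submersions. Every point would then lie on a germ of dimension $d+1$ that lifts into $\Fr_0$, contrary to Lemma~\ref{lem:AS}. So the zero set of $\sigma$ in $\Fr_0$ has codimension greater than $p$ in $\Fr$, and the lemma gives (a).

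Let $B$ be flat and self-adjoint. Taking adjoints in $\nabla B=0$ and comparing types, we find that $\nabla^hB=[\theta,B]=[\bar\theta,B]=0$. Each Hodge component of $B$ is therefore flat. If $B$ is not a scalar, some component of type $(j,-j)$ with $j\geq0$ is not a scalar, and it preserves $F^1$. But $\dim v^\perp>2p$, and an endomorphism that preserves every isotropic $p$-plane is a scalar. The piece of leaf therefore lifts into a proper closed subset of $\Fr_0$. These subsets are parametrized by the non-scalar endomorphisms of $v_0^\perp$, and the lemma gives (b).
\end{proof}

We fix such a $Y$. By (a) and Sard's theorem, the complement of $S^*$ in $S|_{X\setminus Y}$ has real codimension at least three. Hence $S^*$ is connected. By (b) and the theorem of the fixed part, the class of a Hodge locus $Z\not\subseteq Y$ is unique up to a scalar.

\subsection{Singular invariant measures}

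Let $\mu$ be an invariant measure of finite volume. In this section, derivatives are taken along the leaves, and integrals with respect to $\kappa^d\,d\mu$.

\begin{lemma}\label{lem:cutoff}
The restriction of $\theta$ to the leaves is square-integrable. There are compactly supported functions $0\leq\chi_k\leq1$ on $S^*$ with $\chi_k\to1$ and $\int|d\chi_k|^2\to0$.
\end{lemma}

\begin{proof}
Let $y$ be the section that defines $Y$. The Schwarz lemma for period mappings \cite{GS} gives $\|\theta\|\leq C/\|y\|$. The function $\varphi=\log(\|\sigma\|^2\|y\|^{2p+2})$ therefore goes to $-\infty$ outside the compact subsets of $S^*$. Since $\sigma$ is holomorphic on leaves, $dd^c\varphi\geq c_1-C\kappa$.

Let $\chi$ be smooth and nondecreasing, zero on $(-\infty,-2]$ and one on $[-1,\infty)$, and put $\chi_k=\chi(\varphi/k)$. Stokes' theorem for $\chi_k\,d^c\varphi\wedge\kappa^{d-1}$ gives
\[
\int\bigl(k^{-1}\chi'(\varphi/k)\,d\varphi\wedge d^c\varphi+\chi_kc_1\bigr)\wedge\kappa^{d-1}\,d\mu\leq C.
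\]
Both terms are nonnegative, and the trace of $c_1$ is a positive multiple of $|\theta|^2$. Thus $\int|\theta|^2<\infty$ and $\int|d\chi_k|^2\leq C/k$.
\end{proof}

\begin{proposition}\label{prop:minimum}
Let $\Psi_v$ be a measurable family of uniformly Lipschitz convex functions on the spaces $\cP_v$, defined up to constants and locally constant along the leaves. Then on $\mu$-almost every leaf, the Hodge metric minimizes $\Psi_v$ at every point.
\end{proposition}

\begin{proof}
Let $\Sigma_0$ be the Hodge metric, and let $\Sigma_1$ be the minimum of $\Psi_v+\frac12\operatorname{dist}(\Sigma_0,\cdot)^2$. The mapping $\Sigma_0\mapsto\Sigma_1$ does not increase distances \cite{Jost}, and it moves points by a bounded amount. So $\Sigma_1$ is locally Lipschitz along the leaves, and $|d\Sigma_1|\leq|d\Sigma_0|$.

Let $\Sigma_t$ be the geodesic from $\Sigma_0$ to $\Sigma_1$. Its initial velocity $B$ is a bounded, traceless, self-adjoint endomorphism of $v^\perp$. As $\cP_v$ has nonpositive curvature, $u(t)=|d\Sigma_t|^2$ is convex, and so $u'(0)\leq0$. As $\Sigma_0$ is harmonic, $u'(0)=2\dv\br{d\Sigma_0,B}$. Lemma~\ref{lem:cutoff} gives $\int\chi_ku'(0)\to0$, and so $u'(0)=0$ almost everywhere.

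Now $u$ is constant. The formula for the second variation, applied to $u''(0)=0$, shows that $\nabla^hB=0$ and $[\theta+\bar\theta,B]=0$. Thus $B$ is flat, and it vanishes by Proposition~\ref{prop:Y}(b). This means that $\Sigma_0$ minimizes $\Psi_v$.
\end{proof}

\begin{corollary}\label{cor:noflat}
If $\mu\neq0$, there is no measurable family of probability measures $\Pi$ on $\PP(v^\perp)$ that is locally constant along almost every leaf.
\end{corollary}

\begin{proof}
Apply the proposition to $\Sigma\mapsto\int\log|w|_\Sigma\,d\Pi([w])$. This function is then constant on the geodesic between any two Hodge metrics along a piece of leaf. The convex function $\log|w|_\Sigma$ is affine on a geodesic only if $w$ is an eigenvector of its velocity. Hence a line in the support of $\Pi$ has the same orthogonal complement for all these metrics, contrary to Proposition~\ref{prop:Y}(b).
\end{proof}

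\begin{corollary}\label{cor:singular}
If $\mu$ is singular and has no atoms, then $\mu=0$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:local}(a), the local constructions of $\Psi_v$ and $\Pi_v$ fit together outside a null set of leaves. The set $K_v$ contains the Hodge metrics along the leaf, and so it is not split. The constant value of $\Pi_v$ on $K_v$ contradicts Corollary~\ref{cor:noflat}, unless $\mu=0$.
\end{proof}

\subsection{Ergodicity}\label{par:ergodic}

\begin{proposition}\label{prop:ergodic}
A measurable union of leaves in $S^*$ is null or conull for $dv$.
\end{proposition}

We give $X\setminus Y$ a complete K\"ahler metric of Poincar\'e type. It has finite volume, and bounded geometry on local coverings. By the Schwarz lemma and Cauchy's estimates, $\theta$ and its covariant derivatives are bounded.

We replace $S$ by the shell $\frac12<Q(v,v)<2$ in $\shH^{0,0}_\RR$, so that the local leaf spaces become open subsets of $H_\RR$. Extend the characteristic function $F$ of our set by homogeneity. Let $\lambda$ be the Riemannian measure on the shell, and let $m$ be the product of the volume along the leaves and Lebesgue measure on $H_\RR$. Let $\rho^2$ be the smallest eigenvalue of $R=(\theta v)(\theta v)^*$. Up to a constant, $m=\det R\cdot\lambda$. The proof rests on the resulting inequality
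\begin{equation}\label{eq:density}
m\leq C\rho^2\lambda,\qquad\text{where $\lambda$ is a finite measure.}
\end{equation}

\step1 We construct cutoff functions. Let $\chi_0\colon\RR\to[0,1]$ be smooth, zero on $(-\infty,C_0]$ and one on $[2C_0,\infty)$, where $C_0$ is large. Put $\chi_\eps=\beta(Q(v,v))\det\chi_0(R/\eps)$, with $\beta\geq0$ a test function on $(\frac12,2)$ that equals one near $1$. We claim that the derivative along the leaves satisfies
\begin{equation}\label{eq:chi}
\int|d\chi_\eps|\,dm=o(\eps).
\end{equation}

On the total space of $\gr_F^0\shH$, the graph of $\theta v/\sqrt\eps$ is a holomorphic subbundle of $TX\oplus E$. Let $I$ be its second fundamental form, restricted to the horizontal directions of $\nabla^h$. The leaves are horizontal, and $(1+R/\eps)^{-1}$ is a block of the projection onto the orthogonal complement of the graph. Therefore $|d\chi_\eps|\leq C|I|$ along the leaves.

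Put $u=\log\det(1+R/\eps)$. By the curvature formula for a subbundle, the horizontal trace of $dd^cu$ is a positive multiple of $|I|^2$, plus a uniformly bounded term. It is also a multiple of the horizontal Laplacian of $u$, plus $d^cu(\zeta)$, where $\zeta$ is a bounded \emph{real} vertical vector field coming from the curvature of $\nabla^h$. The Laplacian has integral zero for $\lambda$, by completeness. On each fiber, $u=\log\sum|P_j|^2$ for a bounded number of polynomials of bounded degree, and so $|d^cu(\zeta)|\leq C\sum|d\arg P_j|$. The argument of a polynomial has variation on real lines bounded in terms of the degree. Hence $\int|I|^2d\lambda\leq C$, independently of $\eps$. Now \eqref{eq:density} gives
\[
\int|d\chi_\eps|\,dm\leq C\eps\,\lambda\{0<\rho^2\leq2C_0\eps\}^{1/2}=o(\eps).
\]

\step2 We smooth $F$. A vector $w\in H_\RR$ has a unique lift $\hat w$ orthogonal to the leaves. For a unit vector $w$, it has length $O(\rho^{-1})$, and its divergence for $m$ is $O(\rho^{-2})$. Since $\rho$ is Lipschitz, the segment from $v$ to $v+w$ can be lifted, starting at $(x,v)$, whenever $|w|\leq c\rho^2$. Evaluating $F$ at the end point defines $F(v+w)$. The resulting function on a ball in $H_\RR$ does not change when $(x,v)$ moves a little.

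Let $\phi$ be a radial test function of integral one. On the support of $\chi_\eps$, we can now define $f=F*\phi_\eps$, the convolution at scale $\eps=e^{s/2}$ for the Hodge metric $\Sigma$ at $x$. Put $U=D^2f$, with the conventions of Chapter~\ref{ch:local}. Let $o_\eps(x,v)$ be the mean of $|F(v+w)-F(v)|$ over $|w|\leq C\eps$. It is bounded and tends to zero almost everywhere, and $|U|\leq Co_\eps$.

\step3 We prove an identity like \eqref{eq:convex}. Let $A_j$ be the derivatives of $\Sigma$ along an orthonormal frame of the leaf, and consider the one-form $\alpha=\tr(d\Sigma\cdot U^2)$ along the leaves. Then
\begin{equation}\label{eq:L2}
\dv\alpha=\frac12\sum_j|[A_j,U]|^2+\partial_s\sum_j(\tr A_jU)^2+\sum_iD_i\Theta_i,
\end{equation}
where
\[
\Theta_i=\iint K_i(w,w')F(v+\eps w)F(v+\eps w')\,dw\,dw'.
\]
The kernels $K_i$ are smooth, compactly supported, and of integral zero, and they depend smoothly on $\Sigma$ and linearly on $\sum A_j\otimes A_j$.

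To see this, note that $\Sigma$ is harmonic, and so $\dv\alpha$ is the sum of the derivatives of $\tr(\dot\Sigma U^2)$ along the geodesics with velocity $A=A_j$. All terms are translation-invariant quadratic expressions in $F$, and we can compare their Fourier symbols. At the rescaled frequency $\zeta$, put $t=|\zeta|^2$, $a=A(\zeta,\zeta)$, and $h(t)=t^2\hat\phi^2$. The symbol of $\tr(AU^2)$ is $ha/t$, and its derivative along the geodesic is
\[
h\,\frac{|A\zeta|^2t-a^2}{t^2}+h'\,\frac{a^2}{t}.
\]
These are the symbols of $\frac12|[A,U]|^2$ and $\partial_s(\tr AU)^2$. The symmetric kernel $K$ of the difference therefore satisfies $\int K(w+z,w'+z)\,dz=0$. By the Poincar\'e lemma with compact supports, $K=-\sum(\partial_{w_i}+\partial_{w_i'})K_i$. Averaging over the orthogonal group makes $(K_i)$ independent of the frame. It also makes $K_i$ odd, hence of integral zero.

\step4 We multiply \eqref{eq:L2} by $\chi_\eps$ and integrate against $m$. Integration by parts is allowed because the metric on the base is complete and, for fixed $\eps$, everything is bounded. The left-hand side gives $o(\eps)$ by \eqref{eq:chi}.

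For the last term, apply the divergence theorem to $\eps\chi_\eps\hat\Theta$. The derivatives of $\chi_\eps$, of $\Sigma$, and of $\sum A_j\otimes A_j$ are $O(\rho^{-1})$. This term is therefore at most
\[
C\eps\int\rho^{-2}o_\eps\,dm\leq C\eps\int o_\eps\,d\lambda=o(\eps).
\]
By \eqref{eq:density}, we also have $\int|\partial_s\chi_\eps|\,dm=o(\eps)$.

Now integrate over $s\leq s_0$. The boundary term at $-\infty$ vanishes because $U\to0$ almost everywhere, and the one at $s_0$ is nonnegative. With $\eps_0=e^{s_0/2}$, we obtain
\begin{equation}\label{eq:small}
\int_{-\infty}^{s_0}\int\chi_\eps\sum_j|[A_j,U]|^2\,dm\,ds=o(\eps_0).
\end{equation}

\step5 Fix a small foliated chart around a point of $S^*$, with coordinates $t$ along the leaves and $v$ across them. For each $t$, the mapping $F\mapsto[A_j,U]$ is a semiclassical pseudodifferential operator in $v$, with symbol $-\hat\phi\,[A_j,\zeta\otimes\zeta]$. Suppose that these symbols vanish at a small $\zeta\neq0$ for all $t$ and $j$. Then $\ker\zeta$ has a constant orthogonal complement along the leaf, and Proposition~\ref{prop:Y}(b) forces $\ker\zeta=v^\perp$. At such $\zeta$, the operator $v\cdot D$ is elliptic, and it kills $F$.

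Together, the operators thus form an elliptic system on a small annulus. Let $\psi(v)$ be a test function, and let $\vartheta\neq0$ be a radial test function supported in the annulus. The usual parametrix \cite{Zworski} gives
\[
\|\vartheta(-iD)(\psi F)\|_2^2\leq C\int\chi_\eps\sum_j|[A_j,U]|^2\,dm+O(\eps^2).
\]
By \eqref{eq:small}, the integral of $|\widehat{\psi F}|^2$ over $|\zeta|\geq1/\eps$ is $o(\eps)$. By Plancherel's theorem, $\int|F(v+w)-F(v)|^2\,dv=o(|w|)$ locally. Since $F$ takes only the values $0$ and $1$, we can drop the square. The distributional derivative of $F$ is therefore zero. As $S^*$ is connected, this proves Proposition~\ref{prop:ergodic}. \qed

\subsection{Proof of Theorem~\ref{thm:measures}}

The absolutely continuous, singular continuous, and atomic parts of an invariant measure are invariant. The first is a multiple of $dv$ by Proposition~\ref{prop:ergodic}, and the second is zero by Corollary~\ref{cor:singular}.

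The third is a countable combination of leaves of finite volume. By Lelong's inequality, the image of such a leaf in $X\setminus Y$ has locally only finitely many sheets. Its closure is thus an analytic set of finite volume, hence algebraic by the theorems of Bishop and Chow. The monodromy invariants along it (on a double covering, if necessary) form a rational constant sub-Hodge structure containing $v$. By Proposition~\ref{prop:Y}(b), this is the line spanned by $v$. So $v$ is a multiple of an integral class. \qed

\section{Limits of Hodge loci}

\subsection{The case of an arbitrary base}\label{par:limits}

Let $U$ be a small ball with closure in $X_0$. Call $v\in M$ \emph{bad} if, in a slightly larger ball, some component of $L_v$ lies in $Y$. Since $S|_Y$ has dimension $b+2d-2$, the bad classes lie in a compact subanalytic set $N_U$ of dimension at most $b-2$.

For $v\notin N_U$, the zero scheme of $v$ in $E$ has pure dimension $d$, and its current of integration varies continuously with $v$. It puts no mass on $Y$ or on the zero set of $\sigma$. By compactness, we get the following.

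\begin{lemma}\label{lem:uniform}
As $v$ ranges over a compact subset of $M\setminus N_U$, the volume of the part of $L_v\cap U$ within distance $\eta$ of $S\setminus S^*$ goes to zero uniformly with $\eta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For a Hodge locus $Z\not\subseteq Y$, let $\mu_Z$ be the invariant measure that gives weight $\frac12$ to each of its two normalized classes. Its current is $[Z]$.

In (a), we may assume that $\mu_{Z_i}/\deg Z_i$ converges to an invariant measure $\mu$, necessarily of finite volume. Suppose that $\mu$ has an atom on a leaf $L$ with class $v$. For large $i$, the measures $\mu_{Z_i}$ do not charge $L$, and so in each chart they lift to the real blowup of $M$ at $v$. Take a limit of the normalized lifts and restrict it to the exceptional divisor. We get a nonzero measure on $\PP(v^\perp)$ that is locally constant along $L$. This contradicts Corollary~\ref{cor:noflat}, applied to the measure given by $L$.

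By Theorem~\ref{thm:measures}, $\mu$ is therefore a multiple of $dv$. Over a small ball in $X\setminus Y$, no class is bad, and $Z_i$ has $O(\deg Z_i)$ sheets by Lelong's inequality. By Lemma~\ref{lem:uniform}, no mass is lost in $S\setminus S^*$. This proves (a).

For (b), count primitive lattice points in dilated cones. The classes $h/\sqrt{Q(h,h)}$, with $h$ primitive and $0<Q(h,h)\leq K$, become equidistributed for $dv$. The expectation of $\mu_Z/w(Z)$ therefore converges to a multiple of $dv$. Here we use that $N_U$ is a closed null set and that the sheets have bounded volume. By Lemma~\ref{lem:uniform}, this also makes the expected mass near $S\setminus S^*$ uniformly small over each ball.

The laws of $\mu_Z/w(Z)$ are thus tight. Any limit law is carried by invariant measures, and its expectation is at most a multiple of $dv$. Almost all of these measures therefore have finite volume and charge none of the countably many Hodge loci. By Theorem~\ref{thm:measures}, they are multiples of $dv$. Since no mass is lost, the normalization by $w(Z)$ determines the multiple.
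\end{proof}

\subsection{Sections of negative line bundles}\label{par:sections}

In this section and the next, we assume that $X_0=X$, that $n=p+1$, and that the monodromy lies in $G$. Let $A$ be an ample line bundle with curvature $\kappa$, and let $\tilde X$ be the universal covering space. In \cite{Schnell}, a flat class is studied through its image in $(F^1\shH)^*$. We need a similar construction for tensors, with values in a negative line bundle.

\begin{lemma}\label{lem:big}
Let $1\leq k\leq b/2$. For all sufficiently large and divisible $m$, there is a section $s_k$ of $\operatorname{Sym}^m(\wedge^k\shH)^*\otimes A^{-1}$ that does not vanish on all isotropic $k$-planes.
\end{lemma}

\begin{proof}
The lowest graded piece $E_k$ of $\wedge^k\shH$ is $\wedge^kE$ if $k\leq p$, and $\det E\otimes\wedge^{k-p}\gr^0_F\shH$ otherwise. The images of the isotropic $k$-planes are dense in a bundle $\mathcal B\subseteq\PP(E_k)$, consisting of the $k$-planes in $E$ or of the isotropic $(k-p)$-planes in $\gr_F^0\shH$. It suffices to prove that $\cO_{\mathcal B}(1)$ is big. Indeed, Kodaira's lemma then gives a section of $\cO(m)\otimes A^{-1}$ on the isotropic Grassmann bundle, and it lifts to the symmetric power because $G$ is reductive.

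At a unit vector $e$, the curvature of $\cO_{\mathcal B}(1)$ is the sum of the Fubini--Study form on the fiber and a positive multiple of the form $\xi\mapsto|\theta_\xi\bar e|^2$ on the base. It is semipositive, and so we need only one point where it is positive. Now $\bar e=\det V$ for an isotropic plane with $V\subseteq F^1$, respectively $F^1\subseteq V$. If the curvature were degenerate everywhere, the flat projection $(x,V)\mapsto V$ would nowhere be an immersion. Every point of $X$ would then lie on a germ of a curve along which a flat $V$ stays in this position.

The codimension of this condition is
\[
k(p+q)-\tbinom{k+1}{2}\quad\text{if }k\leq p,\qquad p(p+q-k)+\tbinom p2\quad\text{if }k>p.
\]
Both numbers are at least $p+1=n$, because $q\geq2$ and $p+q-k\geq2$. This contradicts Lemma~\ref{lem:AS}.
\end{proof}

\begin{proposition}\label{prop:sections}
Let $\Gamma\subseteq\pi_1(X)$ be a subgroup whose monodromy is not Zariski dense in $G$. For every $v\in M$, with at most two exceptions, there is a holomorphic section $s_v$ of a negative power of $A$ on $\tilde X$, such that:
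\begin{enumerate}
\item For $\gamma\in\Gamma$, the section $\gamma_*s_v$ is a constant multiple of $s_{\gamma v}$.
\item All $s_v$ lie in finitely many finite-dimensional spaces stable under $\pi_1(X)$.
\item The curves in $L_v$ on which $s_v$ vanishes project into a proper Zariski-closed subset of $X$ that is independent of $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Chevalley's theorem, $\Gamma$ preserves a line $\CC t$ in a representation $V$ of $G$, such that $G$ does not preserve this line. Two different stabilizers $G_v=\SO(v^\perp)$ generate $G$. Hence $G_v$ does not fix $t$, except for at most one pair $\pm v$.

Choose equivariant projections from $V$ onto the nontrivial summands in a decomposition into irreducible $G_{v_0}$-modules. By Weyl's construction, each summand embeds into some $\bigotimes_{k\leq b/2}(\wedge^kv_0^\perp)^{\otimes a_k}$, with highest weight vector $\bigotimes(\det V_k)^{\otimes a_k}$ for an isotropic flag $V_\bullet$. Transport these mappings to every $v$ by the action of $G$, and let $t_v$ be the first nonzero image of $t$. Define
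\[
s_v=\Bigl\langle\bigotimes_ks_k^{\otimes a_k},\,t_v^{\otimes m}\Bigr\rangle.
\]
Then (a) and (b) are clear.

By Lemma~\ref{lem:AS}, assertion (c) holds if, for each nonzero vector $\tau$ in one of the summands, the same formula defines a nonzero section on $\Fr_0$. Suppose it does not. As $\Fr_0$ is stable under $G_{v_0}$, the section also vanishes for every point in the closure of the orbit of $[\tau]$, and so for the highest weight vector. As $\Fr_0$ is irreducible, some $s_k$ then vanishes on the image of $V_k$ under every frame in $\Fr_0$.

But these images are dense among isotropic $k$-planes. Indeed, for a general such plane $V'$, the space $V'^\perp\cap F^0$ has dimension $p+q-k$, and its radical has the smaller dimension $|k-p|$. It therefore contains a vector $v$ with $Q(v,v)=1$. By Witt's theorem, some frame takes $(V_k,v_0)$ to $(V',\pm v)$. This contradicts Lemma~\ref{lem:big}.
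\end{proof}

\subsection{No escape of mass}\label{par:escape}

Let $Z_i$ be a generic sequence of Hodge loci; we may assume that they are curves not contained in $Y$. Let $Z_i(v)\subseteq L_v$ be the union of those components of the preimage of $Z_i$ in $\tilde X$ whose normalized class is $\pm v$.

Cover $X$ by finitely many small balls, with a semialgebraic $C^1$ partition of unity. Let $\mathcal U$ be the set of all lifts of these balls to $\tilde X$, and let $\rho_U$ be the lifted functions. Write $U\sim U'$ if the closures meet. For $U\in\mathcal U$, define
\[
\nu_i^U=\frac1{\deg Z_i}\sum_{Z_i(v)\cap\overline U\neq\emptyset}\delta_v.
\]
These measures have a common compact support, and bounded mass by Lelong's inequality. After passing to a subsequence, they converge to measures $\nu^U$ on $M$, equivariant under $\pi_1(X)$.

\begin{proposition}\label{prop:escape}
One has $\nu^U(N)=0$ for every bounded subanalytic set $N\subseteq M$ of dimension less than $b$.
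\end{proposition}

\begin{proof}
Suppose not, and take a counterexample of minimal dimension. We may assume that $N$ is a connected analytic submanifold.

\step1 We find a small group. Put $T=\{g\in G(\RR)\mid\dim(gN\cap N)=\dim N\}$. Let $\mathfrak n$ be the space of those elements of $\operatorname{Lie}G(\RR)$ that are tangent to $N$; it is a proper subspace. By analyticity, $T$ normalizes $\mathfrak n$. If $\mathfrak n\neq0$, then $T$ lies in a proper algebraic subgroup, since $G$ is almost simple.

If $\mathfrak n=0$, then the definable set $T$ is finite. Otherwise it would contain an arc $g_t$ that maps an open piece of $N$ into $N$, and $\dot g_tg_t^{-1}$ would belong to $\mathfrak n$. Subanalytic sets of smaller dimension are null. We can therefore shrink $N$ until $T$ is the finite group of elements that fix $N$ pointwise.

In both cases, the subgroup $\Gamma\subseteq\pi_1(X)$ generated by the preimage of $T$ satisfies the hypothesis of Proposition~\ref{prop:sections}. For large $i$, the section $s_v$ is defined, and is nonzero on every component of $Z_i(v)$, whenever $Z_i(v)\neq\emptyset$. This follows from genericity, and from \cite{CDK} for the two exceptional classes.

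\step2 We find sets with small boundary. Put $\mathbf N=\Gamma N$. For $\gamma\notin\Gamma$, the intersection $\gamma\mathbf N\cap\mathbf N$ is null for every $\nu^U$, by minimality. Consequently
\[
\sum_{U\in\Gamma\backslash\mathcal U}\nu^U(\mathbf N)\leq\sum_{U\in\pi_1(X)\backslash\mathcal U}\nu^U(M)<\infty.
\]
Given $\eta>0$, we can therefore choose a $\Gamma$-equivariant family of open sets $B_U\subseteq M$ with
\[
\sum_{U\sim U'\bmod\Gamma}\nu^U(B_{U'}\mathbin\triangle\mathbf N)<\eta.
\]
We can arrange that $B_U$ is empty outside finitely many orbits, and that its boundary is null for all the limit measures. Define
\[
\chi(x,v)=\sum_U\rho_U(x)\,1_{B_U}(v).
\]
This is a compactly supported function on the curve $C_i=\Gamma\backslash\bigsqcup_vZ_i(v)$.

\step3 We apply Stokes' theorem. The form $d^c\log\|s_v\|^2$ is well defined on $C_i$, and $dd^c\log\|s_v\|^2\geq\kappa$. Hence
\begin{equation}\label{eq:isop}
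\int_{C_i}\chi\,\kappa\leq\int_{C_i}\bigl|d\chi\wedge d^c\log\|s_v\|^2\bigr|.
\end{equation}
The contribution of $Z_i(v)\cap U$ to the right-hand side is zero unless $v\in B_U\mathbin\triangle B_{U'}$ for some $U'\sim U$. In any case, it is bounded by a constant independent of $U$, $v$, $i$, and $\eta$. Indeed, by the coarea formula, it suffices to bound the area of the one-dimensional part of $L_v\cap U$, and the variation of $\arg s_v$ along the level curves of $\rho_{U'}$ on it. By Proposition~\ref{prop:sections}(b), these curves and functions belong to finitely many subanalytic families, and so both quantities are uniformly bounded.

For large $i$, the right-hand side of \eqref{eq:isop} is thus at most $C\eta\deg Z_i$. On the other hand, $\chi(\cdot,v)=1$ on a fixed neighborhood of $\overline U$ if $v\in B_{U'}$ for every $U'\sim U$. By Lelong's inequality, the left-hand side is at least $c(\nu^U(\mathbf N)-2\eta)\deg Z_i$. Letting $\eta\to0$ gives $\nu^U(\mathbf N)=0$, a contradiction.
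\end{proof}

\begin{corollary}\label{cor:curves}
Theorem~\ref{thm:main} holds under the assumptions of \S\ref{par:sections}.
\end{corollary}

\begin{proof}
We have $\nu^U(N_U)=0$. The sheets whose class is close to $N_U$ therefore contribute little to $[Z_i]/\deg Z_i$. By Lemma~\ref{lem:uniform}, the other sheets put little mass near $Y$. So no limit current charges $Y$. By Theorem~\ref{thm:general}(a), every limit is the multiple of $c_p$ of mass one.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Embed $X$ into projective space, and let $X'$ be its intersection with $d-1$ very general hyperplanes. Then $X'$ has dimension $p+1$, the same monodromy group, finite local monodromy everywhere, and a generically immersive period mapping.

By Bertini's theorem, the $Z_i'=Z_i\cap X'$ are Hodge loci in $X'$. They form a generic sequence. Otherwise the Zariski closure of a subsequence would spread out to a proper closed subset of the universal linear section. This subset would contain the entire fibers over the points of infinitely many $Z_i$, and those $Z_i$ would not be Zariski dense. In particular, $\dim Z_i'=1$ and $\dim Z_i=d$ for large $i$.

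Take a finite covering of $X'\cap X_0$ whose monodromy group is torsion-free and contained in $G$. Normalize $X'$ in it, and resolve singularities. The local monodromy is now trivial, and so the variation extends to the resulting projective manifold. Apply Corollary~\ref{cor:curves} to one component over each $Z_i'$, and push forward. This proves the theorem for $X'$. The constant $\int_{X'}c_p\wedge\kappa$ is independent of $X'$: the form $c_p$ becomes smooth and closed after the same procedure over the locus of finite local monodromy, and the sections $X'$ are homologous there.

It is enough to prove the theorem when $\kappa$ is in the hyperplane class. For every Fubini--Study form $\kappa'$, Crofton's formula expresses $\kappa'^{d-1}$ as an average of the currents $[X']$. By dominated convergence, the asserted limit formula holds after multiplication by $\kappa'^{d-1}$. These forms span all $(d-1,d-1)$-forms at each point, and the theorem follows. \qed

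\section{The family of surfaces in $\PP^3$}

\subsection{Verification of the hypotheses}

Let $\shH$ be the primitive cohomology of the smooth surfaces of degree $e\geq4$ in $\PP^3$, twisted to have weight zero. Then $p=\binom{e-1}3$. The monodromy group is Zariski dense in the orthogonal group \cite{Beauville}. By Griffiths' infinitesimal Torelli theorem, the period mapping has rank
\[
\tbinom{e+3}3-16=p+2e^2-14>p.
\]
Theorems~\ref{thm:general} and~\ref{thm:measures} therefore apply to a general linear system of any dimension from $p+1$ up to the number of moduli.

\begin{proof}[Proof of Theorem~\ref{thm:quintic}]
The local monodromy is finite at a surface with only rational double points. Since $p=4$, we have to show that the remaining quintics have codimension at least six.

At a given point of $\PP^3$, quintics realize all $5$-jets. At a non-isolated singular point, the jet is of one of three types:
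\begin{itemize}
\item corank one, with residual function vanishing to order six ($8$ conditions);
\item corank two, with a repeated factor in the residual cubic ($8$ conditions);
\item corank three ($10$ conditions).
\end{itemize}
A surface with such a point has a curve of them, and so these surfaces have codimension at least $8-3+1=6$. An isolated singularity that is not of type $A$ or $D$ has corank three, or has corank two and a residual cubic that is a cube ($9$ conditions). This again gives codimension at least six, and so Theorem~\ref{thm:main} applies.

For the last assertion, note that a countable Zariski-dense collection of irreducible subvarieties contains a generic sequence, and that the real-analytic form $c_4$ does not vanish on any open set.
\end{proof}

\end{document}
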